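\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{On Hilbert's fifth problem for quotients of definable groups in $NIP$ theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}[Theorem]{Problem}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a definably amenable group in a saturated model of an $NIP$ theory, and $H$ any type-definable normal subgroup. We prove that $G/H$ is an inverse limit of finite-dimensional Lie groups. This extends to unbounded index the description of $G/G^{00}$ as a compact group. It is an analogue of the Gleason--Yamabe theorem in which $NIP$ takes the place of local compactness.
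\end{abstract}

\section{Introduction and preliminaries}

Let $G$ be a group definable in a saturated model of a theory $T$, and $H$ a type-definable normal subgroup. Then $G/H$ is a topological group, with the images of the definable sets containing $H$ as a basis of neighbourhoods of the identity. Two cases are well understood. If $H$ has bounded index, this is the logic topology, and $G/H$ is compact, hence an inverse limit of compact Lie groups. If $T$ is stable, then $H$ is an intersection of definable subgroups by a theorem of Hrushovski (see \cite{GST}), and $G/H$ is an inverse limit of discrete groups. In an arbitrary theory nothing of the kind is true: every group with a bi-invariant metric, such as a Banach space, embeds in some $G/H$.

Under $NIP$, Shelah \cite{Shelah} showed that there is a largest bounded quotient $G/G^{00}$. Haskel and Pillay \cite{HP} went past bounded index and found the largest stable quotient $G/G^{st}$. They asked for an example with $G=G^{00}$ in which $G^{st}$ differs from the corresponding intersection of definable groups. Krupi\'nski and Portillo \cite{KP} gave one, a saturated extension of $(\mathbb R,+,[0,1])$. So $NIP$ allows discrete groups, compact groups and $\mathbb R$, and one would like to know what else it allows. We show that for definably amenable groups there is nothing else, whether or not the quotient is stable.

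\begin{Theorem}\label{main}
Assume $T$ has $NIP$. Let $G$ be a definably amenable group in a saturated model of $T$, and $H$ a type-definable normal subgroup. Then $G/H$ is a pro-Lie group. That is:
\begin{enumerate}
\item $G/H$ is complete, and
\item every definable set containing $H$ contains a normal subgroup $K\supseteq H$ of $G$ such that $G/K$, with the quotient topology, is a finite-dimensional real Lie group.
\end{enumerate}
Moreover the identity component of each such $G/K$ is $\mathbb R^n\times C$ with $C$ compact.
\end{Theorem}

Lie groups may have any number of components here, so they include all discrete groups. Definably amenable groups include solvable, pseudofinite, stable and $fsg$ groups, and the theorem appears to be new already for abelian $G$. It follows that $G/H$ is a Lie group if it has no small normal subgroups, and is pro-discrete if it has finite exponent or is a ring with $1$ (Corollary \ref{cor}). The theorem also holds for group topologies with a definable basis in models which are not saturated (Theorem \ref{top}). We have not been able to remove amenability, and we do not claim that $K$ is type-definable. These points are taken up at the end.

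Call a subset of $G$ {\em normal} if it contains $1$ and is closed under inversion and conjugation. Write $X\prec Y$ if finitely many left translates of $Y$ cover $X$. An {\em approximate subgroup} is a symmetric set $X\ni1$ with $X^2\prec X$. Theorem \ref{main} comes from the following statement about a single definable set.

\begin{Theorem}\label{local}
Let $G$ be a definably amenable group in an $NIP$ structure, and $A$ a normal definable subset of $G$. There is $m<\omega$ with the following property. For every normal set $V$ with $V^m\subseteq A$, there are normal sets $N_i\subseteq A^2$, $i<\omega$, such that for all $i$
$$N_{i+1}^2\subseteq N_i,\qquad N_0\prec N_i,\qquad V\prec N_i.$$
In particular $VN_1$ is an approximate subgroup between $V$ and $A^3$.
\end{Theorem}

The point is that no doubling assumption is made on $V$ or $A$. The Lie model theorems of Hrushovski \cite{Hr}, Massicot and Wagner \cite{MW} and Rodr\'iguez Fanlo \cite{RF} start from a hypothesis of that kind, as does the work of Conant and Pillay \cite{CP} on sets of bounded VC-dimension. Here it is the conclusion. The closest result we know which makes no such assumption is due to Bourneuf, Kiladjian and Thomass\'e \cite{BKT}. They show that no relation of bounded VC-dimension separates near pairs from far pairs in all high-dimensional spheres or Hamming cubes, which excludes particular quotients such as infinite-dimensional Hilbert spaces.

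Our proof uses almost stabilizers of a set of finite VC-dimension, as in \cite{AFZ}, \cite{CPT} and \cite{Sisask}. There they are taken with respect to an invariant measure on the whole group. We have instead to build a suitable measure on a bounded power of $V$. The two shattering arguments below descend from the Baldwin--Saxl condition and its type-definable form \cite[Lemma 2.1]{HP}; a similar count of independent changes of value appears in \cite{BKT}. Combining linear programming duality with VC sampling is familiar from the $(p,q)$-theorem \cite{Mat}.

We follow \cite{Simon} for the basics of $NIP$. A group definable in $M$ is identified with its set of $M$-points, and $x^h$ means $h^{-1}xh$. The following is immediate.

\begin{Remark}\label{cover}
The relation $\prec$ is transitive. Let $X,X',Y,Y'$ be normal. Then $XY=YX$ is normal. If $X\prec X'$ and $Y\prec Y'$ then $XY\prec X'Y'$. If $X\prec Y$ then $X\prec X^2\cap Y^2$.
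\end{Remark}

We will quote three results.

\begin{Fact}[Vapnik--Chervonenkis; see {\cite[Chapter 6]{Simon}}]\label{VC}
Let $\mathcal F$ be a family of sets of finite VC-dimension, and $\epsilon>0$. There is $\ell$ such that every finitely supported probability measure is within $\epsilon$, on all members of $\mathcal F$, of the uniform measure on some $\ell$-tuple. Also $\mathcal F$ is totally bounded for the pseudometric $\lambda(D\triangle D')$, for any finitely additive probability measure $\lambda$ defined on it.
\end{Fact}

\begin{Fact}[\cite{CPS}]\label{ext}
If $G$ is a definably amenable group in an $NIP$ structure $M$, there is a left-invariant finitely additive probability measure on the externally definable subsets of $G(M)$.
\end{Fact}

\begin{Fact}\label{lie}
(i) A locally compact group with a basis of conjugation-invariant neighbourhoods of $1$ is pro-Lie, and its identity component is $\mathbb R^n\times C$ with $C$ compact \cite{GM}.
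\newline
(ii) A closed subgroup of a product of pro-Lie groups is pro-Lie \cite{HM}, \cite{Gl}.
\end{Fact}

\section{Proof of Theorem \ref{local}}

Fix $G$ and $A$ as in Theorem \ref{local}, and let $f$ be the characteristic function of $A$. As $A$ is normal, $f(xy)=f(yx)$. Let $d\geq1$ bound the VC-dimension of the sets $\{x:f(bx)=1\}$, $b\in G$.

A {\em random element} is a $G$-valued function on a finite probability space. For two random elements on the same space put
$$\delta(u,u')=\sup_{b\in G}\Pr[f(bu)\neq f(bu')].$$
This is a pseudometric. Since $f(byuz)=f(zbyu)$, we have
\begin{equation}\label{ctx}
\delta(yuz,yu'z)\leq\delta(u,u')\quad\text{whenever $(y,z)$ is independent of $(u,u')$.}
\end{equation}
For $g\in G$ put
$$\|g\|_u=\delta(gu,u),\qquad B(u,\epsilon)=\{g\in G:\|g\|_u\leq\epsilon\}.$$
By (\ref{ctx}), $\|gg'\|_u\leq\|g\|_u+\|g'\|_u$, $\|g^{-1}\|_u=\|g\|_u$, and $\|g^k\|_{u^k}=\|g\|_u$ for $k\in G$.

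The first lemma says that a large ball built inside a small ball is again small.

\begin{Lemma}\label{gain}
If all values of $u$ lie in $B(v,\theta)$, then $B(u,1/2)\subseteq B(v,4\theta)$.
\end{Lemma}
\begin{proof}
We may take $u$ and $v$ independent. Let $\|g\|_u\leq1/2$, fix $b$, and let $p=\Pr[f(bgv)\neq f(bv)]$. Given the value of $v$, we have $f(bguv)=f(buv)$ with probability at least $1/2$. So with probability at least $p/2$, both this equality and $f(bgv)\neq f(bv)$ hold. In that case $f(bguv)\neq f(bgv)$ or $f(buv)\neq f(bv)$. Each of these has probability at most $\theta$, so $p\leq4\theta$.
\end{proof}

The next lemma is our only use of amenability. It is trivial for abelian $G$.

\begin{Lemma}\label{amen}
Let $\eta>0$. There is a normal set $\Sigma$ with $G\prec\Sigma$, such that for every finite $S\subseteq\Sigma^2$ there is a random element $h$ with
$$\delta(x^{hs},x^h)\leq\eta\quad\text{for all }x\in G,\ s\in S.$$
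Consequently $\delta(su^h,u^hs)\leq\eta$ for all $s\in S$ and all $u$ independent of $h$.
\end{Lemma}
\begin{proof}
Let $\mathcal D$ be the family of sets $\{h\in G:f(bx^h)=1\}$, for $b,x\in G$. It is closed under right translation, because $f(bx^{hs})=f(sbs^{-1}x^h)$. Its closure $\overline{\mathcal D}$ in $2^G$ is also closed under right translation, has finite VC-dimension, and consists of externally definable sets. By Fact \ref{ext} and inversion, there is a right-invariant measure $\lambda$ on the externally definable sets. Put
$$\Sigma=\{s\in G:\lambda(D\triangle Ds)\leq\eta/8\text{ for all }D\in\overline{\mathcal D}\}.$$
This is a normal set. The group $G$ acts by isometries on $\overline{\mathcal D}$, which is totally bounded by Fact \ref{VC}. So $G$ can be split into finitely many parts such that $\lambda(Dg\triangle Dg')\leq\eta/8$ for all $D\in\overline{\mathcal D}$, whenever $g,g'$ are in the same part. Then $g^{-1}g'\in\Sigma$, and so $G\prec\Sigma$.

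Suppose that no $h$ works for some finite $S\subseteq\Sigma^2$. Thus for each random element $h$ there is $(D,s)\in\mathcal D\times S$ with $\Pr[h\in D\triangle Ds^{-1}]>\eta$. Let $F\subseteq G$ be finite. By the minimax theorem there is a finitely supported distribution on pairs $(D,s)$ under which each element of $F$ lies in $D\triangle Ds^{-1}$ with probability more than $\eta$. By $NIP$ and Fact \ref{VC} there are then $\ell$ pairs $(D_i,s_i)$, with $\ell$ independent of $F$, such that each element of $F$ lies in at least $\eta\ell/2$ of the sets $D_i\triangle D_is_i^{-1}$. By compactness of $(\overline{\mathcal D}\times S)^\ell$, one $\ell$-tuple does this for all elements of $G$. But each of these $\ell$ sets has measure at most $\eta/4$, a contradiction.

For the last statement, condition on $u$ and use $u^hs=su^{hs}$.
\end{proof}

We come to the main step. What matters is that $\epsilon$ is much smaller than $1/m$, so that Lemma \ref{gain} will let us iterate.

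\begin{Proposition}\label{key}
For every $\alpha>0$ there are $m\geq1$ and $\epsilon>0$, with $m^2\epsilon\leq\alpha$, such that the following holds. For every normal set $Y$ there is a normal set $Y'$ such that
\begin{enumerate}
\item $Y\prec Y'$, and
\item every finite subset of $Y'$ lies in $B(u,\epsilon)$ for some random element $u$ with values in $Y^m$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Put $t=3d$, and choose $q$ so large that $m=2tq$ and $\epsilon=6\cdot2^{-q}$ satisfy $m^2\epsilon\leq\alpha$. Let $\eta>0$ be small; the constants in $O(\eta)$ below depend only on $d$ and $q$. Take $\Sigma$ from Lemma \ref{amen} and put $Y_*=Y^2\cap\Sigma^2$. By Remark \ref{cover}, $Y\prec Y_*$.

Fix $n\geq2d/\eta$. Call a sequence $(a_0,\dots,a_n)$ in $G$ {\em smooth} if for each $b$ there are at most $2d$ indices $l$ with $f(ba_l)\neq f(ba_{l+1})$. There is $n^*$ such that every sequence of length $n^*$ has a smooth subsequence. Indeed, colour each increasing $(d+1)$-tuple by the set of patterns which the functions $f(bx)$ realize on it, and apply Ramsey's theorem. If some $f(bx)$ changed value $2d+1$ times along a homogeneous subsequence, every pattern would be realized on some tuple, hence on all, and $d+1$ points would be shattered.

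The {\em links} of a smooth sequence are the pairs $(a_l,a_{l+1})$. A uniformly random link $(a,a')$ satisfies $\delta(a,a')\leq\eta$.

\vspace{2mm}
\noindent
{\em Claim.} Let $E\subseteq Y_*$ and $S\subseteq\Sigma^2$ be finite, with $\emptyset\neq E\subseteq S$. There is a random element $U$ with values in $Y^m$ such that
\newline
(I) $\delta(U^s,U)=O(\eta)$ for all $s\in S$, and
\newline
(II) every smooth sequence in $E$ has a link $(a,a')$ with $\|a^{-1}a'\|_U\leq2^{-q}+O(\eta)$.

\vspace{2mm}
\noindent
{\em Proof of the claim.} Choose random elements $h_t,h_{t-1},\dots,h_1$, in this order, of the form $h_i=p_i^{-1}p_i'$, with all the $p_i$ and $p_i'$ independent. Here $p_i$ is given by Lemma \ref{amen} for $S$, and $p_i'$ is given by Lemma \ref{amen} for the finite set of all values of $a^{h_j}$ with $a\in E$ and $j>i$.

Consider an array $(z_{i,e})$ of elements of $G$, with rows $i=1,\dots,t$ and $e\in\{0,1\}$. Call row $j$ {\em pivotal} if for some $b_j\in G$ the function
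$$(e_1,\dots,e_t)\mapsto f(b_jz_{1,e_1}\cdots z_{t,e_t})$$
is $e_j$ or $1-e_j$. This is unchanged if the whole array is conjugated. The elements $b_j$ belonging to the pivotal rows are shattered by the functions $x\mapsto f(z_{1,e_1}\cdots z_{t,e_t}x)$. So at most $d$ rows are pivotal.

Let $\pi$ be a probability distribution on the finite set of smooth sequences in $E$. A {\em $\pi$-link} is a uniformly random link of a $\pi$-random sequence. Take $\pi$-links $(a_{i,0},a_{i,1})$ for $i\leq t$, independent of each other and of the $p_i,p_i'$. In the array $z_{i,e}=a_{i,e}^{h_i}$, some row $j=j(\pi)$ is pivotal with probability at most $d/t=1/3$. Conjugating by $h_j^{-1}$ gives the array
$$y_{i,e}=a_{i,e}^{h_ih_j^{-1}},$$
whose row $j$ is $(a_{j,0},a_{j,1})$ and is independent of the remaining rows. Let $\xi_\pi$ consist of $j$ and these remaining rows; we call such an object a {\em screen}. Say that a screen {\em fails at} $(a,a')$ if inserting $(a,a')$ as row $j$ makes that row pivotal. Thus $\xi_\pi$ fails at an independent $\pi$-link with probability at most $1/3$.

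As this holds for every $\pi$, the minimax theorem gives a finite mixture $\xi$ of the $\xi_\pi$ which, for each smooth sequence in $E$, fails at a random link of that sequence with probability at most $1/2$. Hence each smooth sequence in $E$ has a link at which $\xi$ fails with probability at most $1/2$. Attach to $\xi$ the random element
$$u=\prod_{i\neq j}y_{i,0}\in Y^{2t},$$
the product taken in increasing order. We check two properties of $u$.

\vspace{2mm}
\noindent
(a) {\em For $s\in S$ we have $\delta(u^s,u)\leq\eta$, and so $\delta(su,us)\leq\eta$.}

Condition on $\pi$. Since $h_j^{-1}=(p_j')^{-1}p_j$, we have $u=w^{p_j}$ with $w$ independent of $p_j$. Now use the choice of $p_j$.

\vspace{2mm}
\noindent
(b) {\em For $x_0,x_1\in E$ and $b\in G$, the probability that $f(bx_0u)\neq f(bx_1u)$ while $\xi$ does not fail at $(x_0,x_1)$ is $O(\eta)$.}

Condition on $\pi$ and $h_j$. The rows $i\neq j$ are now independent, and $\delta(y_{i,0},y_{i,1})\leq\eta$ by (\ref{ctx}). For $i<j$ and $x\in E$, the choice of $p_i'$ gives $\delta(z_{i,0}x^{h_j},x^{h_j}z_{i,0})\leq\eta$, that is, $\delta(y_{i,0}x,xy_{i,0})\leq\eta$. Fix $e_1,\dots,e_t$. Replace each $y_{i,e_i}$ by $y_{i,0}$, one row at a time, and then move $x_{e_j}$ to the left, one row at a time. By (\ref{ctx}),
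$$\delta(y_{1,e_1}\cdots y_{j-1,e_{j-1}}\,x_{e_j}\,y_{j+1,e_{j+1}}\cdots y_{t,e_t},\ x_{e_j}u)\leq2t\eta.$$
So outside an event of probability $2^{t+1}t\eta$, the function $f(b\,\cdot)$ takes the same value on these two products for all $e_1,\dots,e_t$. If in addition $f(bx_0u)\neq f(bx_1u)$, then $b$ shows that $\xi$ fails at $(x_0,x_1)$. This proves (b).

\vspace{2mm}
Take independent copies $(\xi_1,u_1),\dots,(\xi_q,u_q)$ of $(\xi,u)$, and put $U=u_1\cdots u_q$. Then (I) follows from (a) and (\ref{ctx}). For (II), let $(a,a')$ be a link at which $\xi$ fails with probability at most $1/2$. Fix $b\in G$ and $l\leq q$. By (a), for $x\in\{a,a'\}$,
$$\delta(xU,\ u_1\cdots u_{l-1}\,x\,u_l\cdots u_q)\leq q\eta.$$
Condition on all copies but the $l$th, and apply (b) with $u_{l+1}\cdots u_qbu_1\cdots u_{l-1}$ in place of $b$. We find that the probability that $f(baU)\neq f(ba'U)$ while $\xi_l$ does not fail at $(a,a')$ is $O(\eta)$. The probability that all $q$ screens fail there is at most $2^{-q}$. So $\|a^{-1}a'\|_U=\delta(a'U,aU)\leq2^{-q}+O(\eta)$, and the claim is proved.

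\vspace{2mm}
Let $\|g\|$ be the limit of $\|g\|_U$ along an ultrafilter on the pairs $(E,S)$ which contains all final segments for inclusion. It is symmetric and subadditive. By (I), for $s\in S$,
$$\|g^s\|_U\leq\|g^s\|_{U^s}+2\delta(U^s,U)=\|g\|_U+O(\eta).$$
So if $\eta$ was small enough, then
\begin{equation}\label{conj}
\|g^s\|\leq\|g\|+2^{-q}\quad\text{for all }g\in G,\ s\in\Sigma,
\end{equation}
and, by (II), among any $n^*$ elements of $Y_*$ there are two with $\|a^{-1}a'\|\leq2\cdot2^{-q}$. Hence $Y_*$ is a union of finitely many pieces of diameter at most $4\cdot2^{-q}$ for the pseudometric $\|x^{-1}y\|$.

Put $Y'=\{g:\|g^k\|\leq5\cdot2^{-q}\text{ for all }k\in G\}$, a normal set. It satisfies 2, since $5\cdot2^{-q}<\epsilon$. Write $G=F\Sigma$ with $F$ finite, and sort the elements $y\in Y_*$ according to the pieces containing $y^k$ for $k\in F$. If $y$ and $y'$ are of the same sort, then $y^{-1}y'\in Y'$ by (\ref{conj}). So $Y\prec Y_*\prec Y'$.
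\end{proof}

We now fix the constants. For a tuple $c$ from $G$, write $\|g\|_c$ and $B(c,\epsilon)$ for the notions attached to a uniformly random entry of $c$. Apply Fact \ref{VC} to the sets $\{x:f(bgx)\neq f(bx)\}$. This gives $\ell$ such that each random element $u$ has a {\em sample}, namely a tuple $c\in G^\ell$ with
$$\bigl|\,\|g\|_u-\|g\|_c\,\bigr|\leq1/8\quad\text{for all }g\in G.$$
The sets $B(c,1/4)B(c',1/4)$, for $c,c'\in G^\ell$, are uniformly definable. By $NIP$ there is $r\geq1$ such that no $r$ of them form an independent family. Let $m$ and $\epsilon$ be given by Proposition \ref{key} for $\alpha=1/(32r)$. This is the $m$ of Theorem \ref{local}.

\begin{Definition}
Let $X,X',Y$ be normal sets.
\newline
(i) $Z(Y)$ is the union of the balls $B(u,1/2)$ over all random elements $u$ with values in $Y^m$.
\newline
(ii) $X\ll X'$ means that every finite subset of $X$ lies in $B(u,1/(8r))$ for some $u$ with $B(u,1/2)\subseteq X'$.
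\newline
(iii) A {\em ladder} is a sequence $(X_n)_{n<\omega}$ of normal sets with $X_{n+1}\ll X_n$ for all $n$.
\end{Definition}

Note that $Z(Y)$ is normal, and that $X\ll X'$ implies $X^2\subseteq X'$.

\begin{Corollary}\label{ladder}
For every normal set $Y$ there is a ladder $(X_n)$ such that $X_0=Z(Y)$, $Z(X_1)\subseteq X_0$, and $Y\prec X_n$ for all $n$.
\end{Corollary}
\begin{proof}
Put $Y_0=Y$, let $Y_{n+1}=Y_n'$ be given by Proposition \ref{key}, and put $X_n=Z(Y_n)$. Then $Y\prec Y_{n+1}\subseteq X_n$.

Let $E\subseteq X_{n+1}$ be finite. Each element of $E$ lies in some $B(u,1/2)$ with $u$ taking values in $Y_{n+1}^m$. Finitely many elements of $Y_{n+1}$ suffice to write all the values of these $u$ as products of length $m$, and they lie in $B(v,\epsilon)$ for some $v$ with values in $Y_n^m$. By Lemma \ref{gain}, $E\subseteq B(v,4m\epsilon)$. As $4m\epsilon\leq1/(8r)$ and $B(v,1/2)\subseteq X_n$, we get $X_{n+1}\ll X_n$.

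In particular every finite subset of $X_1$ lies in $B(v,4m\epsilon)$ for some $v$ with values in $Y^m$. Repeating the argument, each element of $Z(X_1)$ lies in $B(v,16m^2\epsilon)$ for some such $v$. Since $16m^2\epsilon\leq1/2$, it lies in $X_0$.
\end{proof}

So far we have made a given set totally bounded, but not a neighbourhood of the identity in the same topology. This will come from comparing two ladders, by a chain condition.

\begin{Lemma}\label{two}
Let $(X_n)$ and $(W_\beta)$ be ladders, and put $\overline X_n=\bigcap_{\beta<\omega}X_nW_\beta$. Then there are $n\geq1$ and $\gamma<\omega$ with $X_n\cap W_\gamma\subseteq\overline X_{n+1}$.
\end{Lemma}
\begin{proof}
Assume there are not. Put $n_j=2(r-j)+1$ for $j=1,\dots,r$. We can successively choose elements $e_j$ and integers $0=\gamma_0<\gamma_1<\dots<\gamma_r$ with
$$e_j\in X_{n_j}\cap W_{\gamma_{j-1}+1},\qquad e_j\notin X_{n_j+1}W_{\gamma_j}.$$
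Then $e_i\in X_{n_j+2}$ for $i<j$, and $e_i\in W_{\gamma_j+1}$ for $i>j$. So there are random elements $u_j,v_j$ with
\begin{align*}
\{e_i:i<j\}&\subseteq B(u_j,1/(8r)), & B(u_j,1/2)&\subseteq X_{n_j+1},\\
\{e_i:i>j\}&\subseteq B(v_j,1/(8r)), & B(v_j,1/2)&\subseteq W_{\gamma_j}.
\end{align*}
Let $c_j,c_j'$ be samples of $u_j,v_j$, and put $D_j=B(c_j,1/4)B(c_j',1/4)$. For $I\subseteq\{1,\dots,r\}$ let $e_I=\prod_{i\in I}e_i$, in increasing order. We show that
$$e_I\in D_j\iff j\notin I,$$
which contradicts the choice of $r$.

Let $x$ and $x'$ be the products of the factors of $e_I$ with $i<j$ and with $i>j$. Then $\|x\|_{u_j}\leq1/8$ and $\|x'\|_{v_j}\leq1/8$. If $j\notin I$, it follows that $e_I=xx'\in D_j$. Suppose that $j\in I$ and $e_I\in D_j$. Then $xe_jx'=yy'$, where $\|y\|_{u_j}\leq3/8$ and $\|y'\|_{v_j}\leq3/8$. Hence
$$e_j=(x^{-1}y)(y'x'^{-1})\in B(u_j,1/2)B(v_j,1/2)\subseteq X_{n_j+1}W_{\gamma_j},$$
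against the choice of $e_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $V$ be normal with $V^m\subseteq A$. Then $Z(V)\subseteq A^2$: if $u$ takes values in $A$ and $\|g\|_u\leq1/2$, then $gu\in A$ for some value of $u$. Apply Corollary \ref{ladder} to $V$ to get a ladder $(X_n)$, and then to $X_1$ to get a ladder $(W_\beta)$. For all $n$ and $\beta$ we have
$$V\prec X_n,\qquad X_1\prec W_\beta,\qquad W_\beta\subseteq Z(X_1)\subseteq X_0\subseteq A^2.$$
Take $n$ and $\gamma$ from Lemma \ref{two}, and let $P=\overline X_{n+1}$. It is normal, and $P^2\subseteq\overline X_n$ because $(X_{n+1}W_{\beta+1})^2\subseteq X_nW_\beta$. We claim that
\begin{equation}\label{open}
P^2\cap W_{\gamma+1}\subseteq P.
\end{equation}
Let $g$ be in the left side, and $\beta\geq\gamma$. Write $g=xw$ with $x\in X_n$ and $w\in W_{\beta+1}$. Then $x\in X_n\cap W_\gamma\subseteq P\subseteq X_{n+1}W_{\beta+1}$, so $g\in X_{n+1}W_\beta$. This holds for all large $\beta$, so $g\in P$.

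Put $N_i=P\cap W_{\gamma+1+i}$. These are normal subsets of $A^2$, and $N_{i+1}^2\subseteq N_i$ by (\ref{open}). Given $i$, let $\beta=\gamma+1+i$. Then $P\subseteq X_1W_{\beta+2}\prec W_{\beta+2}^2\subseteq W_{\beta+1}$. By Remark \ref{cover} and (\ref{open}),
$$P\prec P^2\cap W_\beta\subseteq N_i.$$
As $N_0\subseteq P$ and $V\prec X_{n+1}\subseteq P$, the sets $N_i$ are as required. Finally $(VN_1)^2\prec N_2^4\subseteq N_0\prec N_1$, so $VN_1$ is an approximate subgroup.
\end{proof}

\section{Proof of Theorem \ref{main}}

We prove a little more. In the next statement the model need not be saturated, and the neighbourhoods need not be uniformly definable.

\begin{Theorem}\label{top}
Let $G$ be a definably amenable group in an $NIP$ structure. Let $\tau$ be a group topology on $G$ with a basis of neighbourhoods of $1$ consisting of normal definable sets. Then the Hausdorff completion of $(G,\tau)$ is a pro-Lie group.
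\end{Theorem}
\begin{proof}
Let $\mathcal V$ be such a basis, and $A\in\mathcal V$. Take $m$ from Theorem \ref{local}, choose $V\in\mathcal V$ with $V^m\subseteq A$, and let the sets $N_i$ be given by that theorem. The normal sets $V'N_i$, for $V'\in\mathcal V$ and $i<\omega$, are a basis of neighbourhoods of $1$ for a group topology $\tau_A$ coarser than $\tau$. The $\tau_A$-neighbourhood $VN_0$ is contained in $A^3$. It is totally bounded, since $VN_0\prec N_{i+1}^2\subseteq N_i$ for all $i$. So the Hausdorff completion $L_A$ of $(G,\tau_A)$ is locally compact and has a basis of invariant neighbourhoods of $1$. By Fact \ref{lie}(i) it is pro-Lie.

The sets $A^3$, for $A\in\mathcal V$, also form a basis of neighbourhoods of $1$ for $\tau$. Hence $\tau$ is the supremum of the $\tau_A$, and the completion of $(G,\tau)$ is the closure of the image of $G$ in $\prod_AL_A$. Now apply Fact \ref{lie}(ii).
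\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $U\supseteq H$ is definable, then $\bigcap_{g\in G}(U\cap U^{-1})^g$ is a normal definable set between $H$ and $U$. By compactness, the normal definable sets containing $H$ are thus a basis at $1$ for a group topology on $G$, and there is a small such basis $\mathcal V$. The Hausdorff quotient is $G/H$.

Given a Cauchy filter on $G$, choose for each $V\in\mathcal V$ a translate of $V$ which belongs to it. By saturation these translates have a common point, and the filter converges to that point. So $G/H$ is complete, and it is pro-Lie by Theorem \ref{top}. Each Lie quotient again has a basis of invariant neighbourhoods, so the last assertion follows from Fact \ref{lie}(i).
\end{proof}

\begin{Corollary}\label{cor}
Let $T$, $G$ and $H$ be as in Theorem \ref{main}.
\newline
(i) If some neighbourhood of $1$ in $G/H$ contains no nontrivial normal subgroup, then $G/H$ is a Lie group, and $H$ has bounded index in the group generated by a definable approximate subgroup $X\supseteq H$.
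\newline
(ii) If $G/H$ has finite exponent, then every definable $U\supseteq H$ contains the subgroup generated by some definable $V\supseteq H$. So $G/H$ is an inverse limit of discrete groups.
\newline
(iii) If $R$ is a ring with $1$ definable in a saturated model of $T$, and $I$ is a type-definable ideal, then every definable $U\supseteq I$ contains the ideal generated by some definable $V\supseteq I$. So $R/I$ is an inverse limit of discrete rings.
\end{Corollary}
\begin{proof}
(i) For small enough definable sets the group $K$ of Theorem \ref{main} must be $H$. Take a normal definable $X\supseteq H$ whose image in the Lie group $G/H$ is relatively compact. Then $X^2\prec X$, and $\langle X\rangle/H$ has cardinality at most $2^{\aleph_0}$.

(ii) A Lie group of finite exponent is discrete. So the group $K\subseteq U$ is open, and contains a definable $V\supseteq H$.

(iii) Apply Theorem \ref{main} to $(R,+)$ and $I$, obtaining $K\subseteq U$. Lie groups have no small subgroups, so there is a definable $W\supseteq I$ such that every additive subgroup contained in $W$ lies in $K$. By compactness there is a definable $V\supseteq I$ such that $W$ contains all products $avb$ with $a,b\in R$ and $v\in V$. Integer multiples of such products are again such products. So they all lie in $K$, and so does the ideal generated by $V$.
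\end{proof}

\begin{Remark}
Theorem \ref{main} holds for an arbitrary definable group $G$ in an $NIP$ theory, provided $H$ lies in a definably amenable definable subgroup $G_1$. This is so whenever $H$ is abelian.
\end{Remark}
\begin{proof}
The group $\Gamma_1=G_1/H$ is pro-Lie, and open in the complete group $\Gamma=G/H$. Let $K$ be an arbitrarily small closed normal subgroup of $\Gamma_1$ with Lie quotient. Choose a $\Gamma$-invariant neighbourhood $O\subseteq\Gamma_1$ of $1$ such that all subgroups contained in $O$ lie in $K$. These subgroups generate a closed subgroup $K'\subseteq K$ which is normal in $\Gamma$. One of them is normal in $\Gamma_1$ with Lie quotient. So $\Gamma_1/K'$, and hence $\Gamma/K'$, is a Lie group.

If $H$ is abelian, then by compactness it lies in a definable set $V$ of pairwise commuting elements, and we take $G_1$ to be the centre of $C_G(V)$.
\end{proof}

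\vspace{3mm}
We close with some examples and two problems. The inverse limit in Theorem \ref{main} cannot be avoided. In $ACVF$, fix a value $\gamma>0$, and let $G$ be the additive group and $H=\{x:v(x)\geq n\gamma\text{ for all }n\}$. Then $G/H$ is not locally compact.

Normality cannot be dropped either. In the same field let $G$ be the solvable group of maps $x\mapsto ax+b$. Let $V_n$ be defined by $|v(a)|\leq\gamma/n$ and $v(b)\geq-\gamma/n$, so that $\bigcap_nV_n$ is a subgroup. A finite power of $V_n$ contains all translations with $v(b)\geq-4\gamma$, and these are not covered by finitely many translates of $V_1$. So there is no approximate subgroup between $V_n$ and $V_1$.

The existence of $G^{st}$ only needs $NIP$ in a form which makes sense for hyperdefinable groups \cite[Remark 2.3]{HP}. By contrast, we depend on the ambient theory being a classical one. Let $G$ be an ultraproduct of the groups $\mathbb F_2^n$, and $H$ the subgroup of vectors of infinitesimal relative weight. Then $G/H$ is the additive group of an atomless probability algebra, which as a metric structure is stable. But it has exponent $2$ and no proper open subgroup, so it is not pro-Lie.

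\begin{Problem}
Does Theorem \ref{main} hold for every definable group in an $NIP$ theory?
\end{Problem}

\begin{Problem}
In the situation of Theorem \ref{main}, is $H$ an intersection of definable approximate subgroups?
\end{Problem}

\end{document}
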